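# Essential self-adjointness on Riemannian path and loop spaces, and the Sobolev regularity of filtering

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be any compact Riemannian manifold. We prove that the Ornstein–Uhlenbeck operators on its based path space and on its pinned path and loop spaces are essentially self-adjoint on smooth cylinder functions. The same holds for the damped operator on path space. We also prove that conditioning on the solution of a gradient Brownian system is a bounded operator on the Malliavin–Sobolev space $\mathbb D^{2,1}$. These results settle the Markov uniqueness problem for these spaces and answer questions of Elworthy and Li.

## 1. Introduction

Let $M$ be a compact connected Riemannian manifold of dimension $d$, without boundary. Fix $o\in M$ and an orthonormal frame $u_0$ at $o$. We treat two measures $\mu$ on paths $x:[0,1]\to M$ together:

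- $\theta=0$: the law of Brownian motion from $o$, with generator $\frac12\Delta$.
- $\theta=1$: the law of the Brownian bridge from $o$ to a point $y$. The choice $y=o$ gives the loop space.

Let $u_t$ be the Levi-Civita horizontal lift of $x$, and $B$ its anti-development. Let $H$ be the space of $h:[0,1]\to\mathbb R^d$ with $h_0=0$, $\theta h_1=0$ and $|h|^2=\int_0^1|\dot h|^2<\infty$. The class Cyl consists of the functions $F=f(x_{s_1},\dots,x_{s_k})$ with $f$ smooth. For these, put
$$\langle DF,h\rangle=D_hF=\sum_i\langle\nabla_if,u_{s_i}h_{s_i}\rangle,\qquad \mathcal E(F,F')=\mathbb E\langle DF,DF'\rangle .$$
The closure of $\mathcal E$ is the Dirichlet form of Driver and Röckner [DR]. Its domain is denoted $\mathbb D^{2,1}(\mu)$. The *Ornstein–Uhlenbeck operator* $L:\mathrm{Cyl}\to L^2(\mu)$ is defined by $\mathcal E(F,F')=-\mathbb E[F'LF]$.

When $\theta=0$ one can instead use the uniformly equivalent *damped* norm $\int_0^1|\dot h+\frac12\mathrm{Ric}_{u}h|^2$. This gives a form $\tilde{\mathcal E}$ and an operator $\tilde L$.

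**Theorem A.** *The operator $(L,\mathrm{Cyl})$ is essentially self-adjoint in $L^2(\mu)$, for both $\theta=0$ and $\theta=1$. So is $(\tilde L,\mathrm{Cyl})$. In each case the cylinder functions based at dyadic times already form a core.*

For the second theorem take $\theta=0$. Let $W$ be the canonical Brownian motion on $\Omega=C_0([0,1];\mathbb R^m)$. Let $X(x):\mathbb R^m\to T_xM$ be smooth in $x$ and satisfy
$$XX^*=\mathrm{id},\qquad \nabla_v(Xe)=0\quad\text{for }v\in T_xM,\ e\perp\ker X(x).$$
The orthogonal projections given by an isometric embedding are an example. The solution of $dx=X(x)\circ dW$, $x_0=o$, has law $\mu$. Let $\mathcal I:W\mapsto x$ be the Itô map and let $\Pi=\mathbb E[\,\cdot\mid x]$. We identify a function $f$ on path space with $f\circ\mathcal I$.

**Theorem B.** *The filter $\Pi$ is bounded from $\mathbb D^{2,1}(\Omega)$ to $\mathbb D^{2,1}(\mu)$, and hence from $\mathbb D^{2,1}(\Omega)$ to itself. In particular, $f\in\mathbb D^{2,1}(\mu)$ if and only if $f\circ\mathcal I\in\mathbb D^{2,1}(\Omega)$.*

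**Corollary C.** *For each of the three operators in Theorem A, written here as $L$, the following hold.*

1. *Markov uniqueness holds.*
2. *Weak and strong Sobolev spaces agree: if $f\in L^2(\mu)$ and $|\mathbb E[fLF]|\le C\|F\|_{\mathbb D^{2,1}}$ for all $F\in\mathrm{Cyl}$, then $f\in\mathbb D^{2,1}(\mu)$.*
3. *Every solution of the martingale problem for $(L,\mathrm{Cyl})$ whose one-time marginals all equal $\mu$ is Markov with semigroup $e^{t\bar L}$.*

### Previous results

Essential self-adjointness is classical on flat Wiener space. Aida proved it for certain submanifolds of finite codimension in Wiener space [A1], and for path and loop groups with their invariant calculus [A2]; see also Acosta [Ac]. Eberle [Eb] characterised Markov uniqueness by the equality of weak and strong Sobolev spaces.

Elworthy and Li [EL1, EL2] approached the Riemannian case by filtering out redundant noise, the technique of [EY] whose geometry is developed in [ELL]. They proved that:

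- Markov uniqueness for $\tilde L$ is equivalent to the last assertion of Theorem B.
- It holds for connections that admit an Itô map with no redundant noise.
- Every $x$-measurable element of $\mathbb D^{2,2}(\Omega)$ belongs to $\mathbb D^{2,1}(\mu)$.

For the Levi-Civita connection they record essential self-adjointness and Markov uniqueness as open. Theorem B answers Problem 2 of [EL1], where the assertion is noted for finite chaos and for exponential martingales. It therefore also answers Problems 1 and 3 there. I know of no later solution of these questions, or of the loop space problem for general $M$.

### Method

For Theorem A we solve a resolvent equation on a space of geodesic polygons with $n$ edges. The use of polygons follows Andersson and Driver [AD], and approximating resolvent equations is a standard route to uniqueness [Eb].

The difficulty is that $L$ does not preserve cylinder functions. Even its second-order coefficients depend on the holonomy between the vertices. We show that these holonomy errors, being conditionally independent and almost centred, cost only $n^{-1/2}$ times a weighted Hessian norm. A Bochner identity bounds that norm by $n^{1/2}$ times the gradient, up to a negligible term. The two powers cancel, and a large resolvent parameter absorbs what remains.

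Theorem B is proved by induction on the chaos degree. The key is an inequality with leading constant exactly one (Lemma 7).

Throughout, $C$ depends only on the fixed geometric data. For a frame $u$ we write $R_u(\xi,\eta)=u^{-1}R(u\xi,u\eta)u$, with the sign convention $\mathrm{Ric}_u\xi=\sum_aR_u(\xi,e_a)e_a$.

## 2. Preliminaries

Let $p_t$ be the heat kernel, let $r=\operatorname{dist}(x,z)$, and let $0<t\le1$. We use the standard bounds (see [H, Chapter 5] for the gradient bound and for bridges)
$$C^{-1}t^{-d/2}e^{-Cr^2/t}\le p_t(x,z)\le Ct^{-d/2}e^{-r^2/(Ct)},\qquad |\nabla_x\log p_t|\le C(r/t+t^{-1/2}).\tag{1}$$
Let $\tau_{x,z}$ be parallel transport along the short geodesic, and $/\!/_t$ stochastic parallel transport. Let $\mathbb E^t_{x,z}$ denote expectation for the bridge of duration $t$. For small $t$ and $r$,
$$p_t(x,z)=(2\pi t)^{-d/2}e^{-r^2/2t+O(t+r^2)},\qquad \mathbb E^t_{x,z}[/\!/_t]=\tau_{x,z}+O(tr+t^2).\tag{2}$$

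To see this, recall that the heat kernels of the scalar Laplacian and of the connection Laplacian on $TM$ both have the form
$$(2\pi t)^{-d/2}e^{-r^2/2t}(\Phi_0+t\Phi_1+O(t^2)),$$
uniformly near the diagonal [Lu, Theorem 1.1]. The scalar coefficient $\Phi_0$ is $1+O(r^2)$. Moreover $\Phi_0^{TM}=\Phi_0\tau_{x,z}^{-1}$ and $\Phi_1^{TM}(x,x)=\Phi_1(x,x)I$ [BGV, §2.5]. By the Feynman–Kac formula, the quotient of the two kernels is $\mathbb E^t_{x,z}[/\!/_t^{-1}]$. This gives (2).

**Lemma 1.** *Under the bridge from $x$ to $z$ of duration $t\le1$, the anti-development is a Brownian motion plus a process whose total variation has $L^p$ norm at most $C_p\,\omega\sqrt t$, for every $p<\infty$. Here $\omega=(1+r^2/t)^{1/2}$.*

*Proof.* The drift is $u_s^{-1}\nabla\log p_{t-s}(x_s,z)$. For $s\ge t/2$, (1) bounds the density of $x_s$ by $Ce^{C\omega^2}p_{t-s}(\cdot,z)$. Hence, for a small $c>0$,
$$\mathbb E\exp\big(c\operatorname{dist}(x_s,z)^2/(t-s)\big)\le Ce^{C\omega^2}.$$
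This gives $\|\operatorname{dist}(x_s,z)\|_p\le C_p\omega\sqrt{t-s}$. For $s\le t/2$ the same bound follows by time reversal and the triangle inequality. By (1) the drift has $L^p$ norm at most $C_p\omega(t-s)^{-1/2}$. Integrate in $s$. ∎

For Lipschitz $h\in H$ put
$$q_h(t)=\int_0^tR_{u_s}(\circ dB_s,h_s),\qquad \delta_h=\int_0^1\big\langle\dot h_s+\tfrac12\mathrm{Ric}_{u_s}h_s,\,dB_s\big\rangle .$$
The derivation $D_h$ extends to smooth functions $F$ of finitely many frames $u_s$. It moves $u_s$ horizontally by $u_sh_s$ and vertically by $u_sq_h(s)$. Driver's integration by parts formula [D1, D2] states that, for $\theta=0$,
$$\mathbb E[D_hF]=\mathbb E[F\delta_h].\tag{3}$$

The formula also holds for $\theta=1$ when $F$ involves only times $s<1$, which is all we need. Indeed, if $h$ vanishes on $[1-\eta,1]$, apply the unpinned formula to $Fp_\eta(x_{1-\eta},y)$. For general $h$, cut off linearly on $[1-2\eta,1-\eta]$ and let $\eta\to0$ using Lemma 1.

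If $F\in\mathrm{Cyl}$ is based on a partition, then $DF$ lies in the subspace of $H$ of functions that are piecewise linear on that partition. Let $(h^\alpha)$ be a finite Parseval frame of this subspace, meaning that $\sum_\alpha h^\alpha\otimes h^\alpha$ is the identity. Then (3) gives
$$LF=\sum_\alpha\big(D_{h^\alpha}D_{h^\alpha}F-\delta_{h^\alpha}D_{h^\alpha}F\big)\in L^2(\mu).\tag{4}$$
For a partition point $t$ and any $s$,
$$\sum_\alpha h^\alpha_s(h^\alpha_t)^T=G(s,t)I,\qquad G(s,t)=s\wedge t-\theta st.\tag{5}$$

## 3. Geodesic polygons

Let $n$ be a large power of two. Put $\varepsilon=n^{-1/2}$, $t_j=j/n$, $I_j=[t_{j-1},t_j]$ and $x_j=x_{t_j}$. Write $\partial w_j=w_j-w_{j-1}$ for any sequence $w$. The *skeleton* $(x_j)$ is a point of $M^{n-\theta}$. Define
$$\omega_j=\big(1+n\operatorname{dist}(x_{j-1},x_j)^2\big)^{1/2},\qquad \Phi=\frac1n\sum_{j=1}^ne^{\omega_j}.$$

**Lemma 2.** *There is a constant $K$ such that $\mu(\Phi>K)\le C/n$.*

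*Proof.* Under Wiener measure, (1) gives $\mathbb E[e^{2\omega_j}\mid\mathcal F_{t_{j-1}}]\le C$. Thus each partial sum of $\Phi$ is at most a constant plus a centred variable of variance $O(1/n)$. Apply Chebyshev's inequality.

For $\theta=1$, the first half of the path and the reversed second half each have a bounded density with respect to a Wiener measure. Apply the same estimate to each half. ∎

Let $\mathcal U_n=\{\Phi<K+2\}$. On this set
$$\max_j\omega_j\le C\log n,\qquad \sum_j\omega_j^m\le C_mn\quad\text{for every }m.\tag{6}$$
In particular, consecutive vertices are joined by short geodesics. Let $v_j$ be the transport of $u_0$ to $x_j$ along this polygon. Set
$$\xi_j=v_{j-1}^{-1}\exp_{x_{j-1}}^{-1}x_j,\qquad \mathsf e_j=\tfrac n2|\xi_j|^2,\qquad R_j=R_{v_{j-1}},\qquad \mathrm{Ric}_j=\mathrm{Ric}_{v_{j-1}}.$$
Then $|\xi_j|\le\varepsilon\omega_j$, so $\sum|\xi_j|^2\le C$ and $\sum|\xi_j|\le C\sqrt n$.

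Give $\mathcal U_n$ the measure
$$\nu_n=(n/2\pi)^{nd/2}e^{-\sum\mathsf e_j}\,\mathrm{vol}.$$
By (2), the law of the skeleton lies between $C^{-1}\nu_n$ and $C\nu_n$ on $\mathcal U_n$. In Sections 3–7, $\|\cdot\|$ is the norm of $L^2(\nu_n)$ and $\operatorname{div}$ is the divergence for $\nu_n$. The symbol $\nabla$ denotes the Levi-Civita connection of the *product* metric.

Let $H_n\subset H$ consist of the functions that are linear on each $I_j$. For $w\in H_n$ define the vector field $X_w=(v_jw_j)_j$. This identifies every tangent space of $\mathcal U_n$ with $H_n$, and we measure tangent vectors in the norm of $H$. Note that $|w|_\infty\le|w|$.

Let $\bar D\psi\in H_n$ be the resulting gradient of a function $\psi$. Write $\mathsf H(w,w')=\nabla^2\psi(X_w,X_{w'})$, and regard $\mathsf H$ also as a symmetric operator on $H_n$.

Along the $j$th edge, the Jacobi field induced by $X_w$ is, in the parallel frame,
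$$(1-s)w_{j-1}+sw_j+O\big(|\xi_j|^2(|w_{j-1}|+|w_j|)\big),$$
with the error measured in $C^1[0,1]$. The variation formula for parallel transport therefore gives $\nabla_{X_w}v_j=v_j\bar q_w(j)$, where $\bar q_w(j)$ is skew, $\bar q_w(0)=0$, and
$$\partial\bar q_w(j)=\tfrac12R_j(\xi_j,w_{j-1}+w_j)+O\big(|\xi_j|^2(|w_{j-1}|+|w_j|)\big).\tag{7}$$
In particular $|\bar q_w(j)|\le C\sqrt n\,|w|_\infty$. The first and second variations of energy give
$$X_w\mathsf e_j=n\langle\xi_j,\partial w_j\rangle,\qquad \nabla^2\mathsf e_j(X_w,X_{w'})=n\langle\partial w_j,\partial w'_j\rangle+O(\omega_j^2|w|_\infty|w'|_\infty).\tag{8}$$
It follows that $|\bar D\omega_j|\le1$.

The Riemannian divergence of $X_w$ is the trace of the map $w'\mapsto(\bar q_{w'}(j)w_j)_j$. By (7) and (8),
$$\bar\delta_w:=-\operatorname{div}X_w=\sum_j\big\langle\xi_j,\;n\,\partial w_j+\tfrac12\mathrm{Ric}_jw_j\big\rangle+O(|w|_\infty).\tag{9}$$

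For $\alpha=(k,a)$ with $1\le k\le n$ and $1\le a\le d$, put
$$h^\alpha_j=\varepsilon(1_{j\ge k}-\theta t_j)e_a,\qquad Y_\alpha=X_{h^\alpha},\qquad\bar\delta_\alpha=\bar\delta_{h^\alpha}.$$
In sums over $\alpha$, the letter $k$ always denotes its first component. Since $\langle w,h^{k,a}\rangle=\varepsilon^{-1}\langle\partial w_k,e_a\rangle$, the $h^\alpha$ form a Parseval frame of $H_n$. They satisfy
$$|h^\alpha|_\infty\le C\varepsilon,\qquad \nabla_{X_w}Y_{k,a}=\sum_{a'}\langle\bar q_w(k)e_a,e_{a'}\rangle Y_{k,a'}+X_{E_\alpha w},\qquad |E_\alpha w|\le C|w|_\infty.\tag{F}$$
Indeed, $(E_\alpha w)_j=(\bar q_w(j)-\bar q_w(k))h^\alpha_j$. The first factor vanishes at $j=k$, the only place where $|\partial h_j^\alpha|$ can exceed $\varepsilon^3$. So the increments of $E_\alpha w$ are at most $C(\varepsilon|\xi_j|+\varepsilon^2)|w|_\infty$, which proves the bound.

Our approximating operator is the symmetric elliptic operator
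$$L_n\psi=\operatorname{div}\sum_\alpha(Y_\alpha\psi)Y_\alpha=\sum_\alpha(Y_\alpha Y_\alpha\psi-\bar\delta_\alpha Y_\alpha\psi).$$

## 4. A weighted Hessian estimate

Define $\mathcal N^2=\sum_\alpha\omega_k^4|\mathsf Hh^\alpha|^2$. Note that $\mathcal N\ge|\mathsf H|_{HS}$.

**Proposition 3.** *For $\psi\in C_c^\infty(\mathcal U_n)$,*
$$\|\mathcal N\|^2\le Cn\|\bar D\psi\|^2+C(\log n)^4\|L_n\psi\|^2.$$

*Proof.* For compactly supported vector fields, the integrated Bochner identity for the product connection reads
$$\int\operatorname{div}V\operatorname{div}V'\,d\nu_n=\int\big(\operatorname{tr}(\nabla V\circ\nabla V')+\mathcal R(V,V')\big)\,d\nu_n,\tag{10}$$
where $\mathcal R=\mathrm{Ric}^{M^{n-\theta}}+\sum_j\nabla^2\mathsf e_j$. The trace does not depend on a metric, so we may compute it in $H_n$.

For $\sigma_k=1$ or $\sigma_k=\omega_k^4$, put
$$V_\sigma=\sum_\alpha\sigma_k(Y_\alpha\psi)Y_\alpha,\qquad \Sigma=\sum_\alpha\sigma_k\,h^\alpha\otimes h^\alpha.$$
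By (6) and (F), $|V_\sigma|_\infty\le C|\bar D\psi|$ and $|V_\sigma|\le C(\log n)^4|\bar D\psi|$. By (8),
$$|\mathcal R(V,V')|\le C|V||V'|+Cn|V|_\infty|V'|_\infty.$$
Thus the curvature term is at most $Cn|\bar D\psi|^2$ for any pair of these fields.

When we differentiate $V_\sigma$, the two terms containing $\bar q_w(k)$ cancel by skew-symmetry. Therefore $\nabla V_\sigma=\Sigma\mathsf H+T_\sigma$, where
$$T_\sigma w=\sum_\alpha\sigma_k\big(\langle\bar D\psi,E_\alpha w\rangle h^\alpha+(Y_\alpha\psi)E_\alpha w\big)+\sum_\alpha(X_w\sigma_k)(Y_\alpha\psi)h^\alpha .$$
A Parseval frame satisfies $|\sum c_\alpha h^\alpha|^2\le\sum c_\alpha^2$. So the first sum has norm at most $C\sqrt n\,|w|_\infty|\bar D\psi|$. The second sum vanishes for $\sigma=1$, and otherwise has Hilbert–Schmidt norm at most $C(\log n)^3|\bar D\psi|$. Since $|h^\alpha|_\infty\le C\varepsilon$, we obtain
$$|T_1h^\alpha|\le C|\bar D\psi|,\qquad |T_\sigma|_{HS}\le C\sqrt n\,|\bar D\psi| .$$

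From now on $\sigma_k=\omega_k^4$. Then $\operatorname{tr}(\mathsf H\Sigma\mathsf H)=\mathcal N^2$, and
$$|\operatorname{tr}(T_1\Sigma\mathsf H)|=\Big|\sum_\alpha\sigma_k\langle T_1h^\alpha,\mathsf Hh^\alpha\rangle\Big|\le C\sqrt n\,|\bar D\psi|\,\mathcal N .$$
Estimating the other two terms by Hilbert–Schmidt norms gives
$$\operatorname{tr}(\nabla V_1\circ\nabla V_\sigma)\ge\tfrac12\mathcal N^2-Cn|\bar D\psi|^2.$$
Now apply (10) to the pairs $(V_1,V_\sigma)$ and $(V_\sigma,V_\sigma)$:
$$\tfrac12\|\mathcal N\|^2\le\|L_n\psi\|\,\|\operatorname{div}V_\sigma\|+Cn\|\bar D\psi\|^2,$$
$$\|\operatorname{div}V_\sigma\|^2\le C(\log n)^4\|\mathcal N\|^2+Cn\|\bar D\psi\|^2 .$$
Young's inequality finishes the proof. ∎

## 5. Comparison of $L$ and $L_n$

Condition on a skeleton in $\mathcal U_n$, and write $\mathbb E_*$ for the conditional expectation. The pieces of path over the intervals $I_j$ are then independent bridges.

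We write $Z=O_j(r)$ if, for some fixed $m$ and every $p<\infty$,
$$(\mathbb E_*|Z|^p)^{1/p}\le C_p\,\omega_j^m\,r,$$
uniformly in $n$, the indices and the skeleton. We define $O_{kl}(r)$ likewise with weight $(\omega_k\omega_l)^m$, and $O(r)$ with no weight. These bounds can be multiplied, by Hölder's inequality. By (6), $\sum_jO_j(r)=O(nr)$.

The orthogonal matrix $g_j=v_j^{-1}u_{t_j}$ compares the two parallel transports.

**Lemma 4.** *There are conditionally independent, conditionally centred matrices $\kappa_j=O_j(1)$ with $\mathbb E_*|\kappa_j|^2\le C\omega_j^4$, such that*
$$g_j=I+O(\varepsilon),\qquad n\,\partial g_j=\kappa_j+O_j(\varepsilon).\tag{11}$$
*Also $\sup_{s\in I_j}\operatorname{dist}(u_s,v_{j-1})=O_j(\varepsilon)$. If $T_s$ is adapted, $\bar T$ is a bounded function of the skeleton, and $\sup_{I_j}|T_s-\bar T|=O_j(\varepsilon)$, then*
$$\int_{I_j}T_s\,dB_s=\bar T\xi_j+O_j(\varepsilon^2).\tag{12}$$

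*Proof.* All norms in this proof are conditional. Lemma 1 and the Burkholder–Davis–Gundy inequality give, for adapted $T$,
$$\Big\|\sup_{t\in I_j}\Big|\int_{t_{j-1}}^tT\,dB\Big|\Big\|_p\le C_p\,\varepsilon\omega_j\,\big\|\sup_{I_j}|T|\big\|_{2p}.\tag{13}$$
Put $u=u_{t_{j-1}}$. Itô's formula and (13) give $\|\sup_{I_j}\operatorname{dist}(u_s,u)\|_p\le C_p\varepsilon\omega_j$. Let $\mathcal H_a$ be the standard horizontal fields on the frame bundle, and let $\Psi$ be a smooth function there. A second application gives
$$\Big\|\Psi(u_{t_j})-\Psi(u)-\sum_a\mathcal H_a\Psi(u)\,\partial B^a_j\Big\|_p\le C_p\varepsilon^2\omega_j^2 .$$
Apply this to the two functions
$$u'\mapsto u^{-1}\exp^{-1}_{x_{j-1}}(\pi u'),\qquad u'\mapsto(\tau_{x_{j-1},\pi u'}u)^{-1}u',$$
cut off at a fixed distance from $x_{j-1}$. Here $\pi$ is the bundle projection. Their horizontal derivatives at $u$ are $e_a$ and $0$ respectively. With $\eta_j=g_jg_{j-1}^{-1}$ we obtain
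$$\|\partial B_j-g_{j-1}^{-1}\xi_j\|_p+\|\eta_j-I\|_p\le C_p\varepsilon^2\omega_j^2 .\tag{14}$$

The matrix $\eta_j$ is parallel transport along the $j$th bridge, read in the frames $v_{j-1}$ and $v_j$. So the $\eta_j$ are conditionally independent, and (2) gives $\mathbb E_*\eta_j=I+O_j(\varepsilon^3)$. Put $\kappa_j=n(\eta_j-\mathbb E_*\eta_j)$. Then
$$\partial g_j=\varepsilon^2\kappa_jg_{j-1}+O_j(\varepsilon^3).$$
The first terms on the right are martingale differences. Burkholder's inequality and (6) give $g_j=I+O(\varepsilon)$, and (11) follows. The remaining assertions follow from (11), (13) and (14). ∎

Fix $\psi\in C_c^\infty(\mathcal U_n)$. Extended by zero, it is a cylinder function. For a family of $d\times d$ matrices $\Gamma_{kl}$, write
$$\mathsf H[\Gamma]=\sum_{k,l,a,a'}\Gamma_{kl}^{aa'}\,\nabla_k\nabla_l\psi(v_ke_a,v_le_{a'}).$$
Expanding (4) and the definition of $L_n$ gives
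$$L\psi=\mathsf H[\Gamma]+\langle gb,\bar D\psi\rangle,\qquad L_n\psi=\mathsf H[\bar\Gamma]+\langle\bar b,\bar D\psi\rangle .\tag{15}$$
Here $(gb)_j=g_jb_j$, and
$$\Gamma_{kl}=G(t_k,t_l)g_kg_l^T,\qquad \bar\Gamma_{kl}=G(t_k,t_l)I,$$
$$b_j=\sum_\alpha\big(q_{h^\alpha}(t_j)-\delta_{h^\alpha}\big)h^\alpha_j,\qquad \bar b_j=\sum_\alpha\big(\bar q_{h^\alpha}(j)-\bar\delta_\alpha\big)h^\alpha_j .$$
Put $A_{kl}=n^2\partial_k\partial_l(\Gamma-\bar\Gamma)_{kl}$, the mixed difference in the two indices. Note that $A_{lk}=A_{kl}^T$.

**Lemma 5.** *There are bounded matrices $c_{kl},c'_{kl},c''_{kl}$, depending only on the skeleton, such that*
$$A_{kk}=O_k(1),\qquad A_{kl}=\kappa_kc_{kl}+c'_{kl}\kappa_l^T+\kappa_kc''_{kl}\kappa_l^T+O_{kl}(\varepsilon)\quad(k<l).\tag{C1}$$
*Moreover,*
$$\partial\bar b_j=O_j(\varepsilon),\qquad\partial(b-\bar b)_j=O_j(\varepsilon^2),\qquad\sup_j\|b_j\|_{L^8(\mu)}\le C.\tag{C2}$$

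*Proof.* Since $\Gamma_{kk}=\bar\Gamma_{kk}$, we have $A_{kk}=n^2G(t_{k-1},t_k)\,\partial g_k(\partial g_k)^T=O_k(1)$.

For $k\le l$ we can factor $\Gamma_{kl}=g_kS_k(g_lQ_l)^T$, with $S_k=t_kI$ and $Q_l=(1-\theta t_l)I$. So for $k<l$ the mixed difference of $\Gamma$ is $\partial(gS)_k\,\partial(gQ)_l^T$. By (11),
$$n\,\partial(gS)_k=n\,\partial S_k+\kappa_kS_{k-1}+O_k(\varepsilon),$$
and likewise for $Q$. This proves (C1).

By (5) and (7), the terms involving $q$ and $\bar q$ in $b_j$ and $\bar b_j$ both have the form $(1-\theta t_j)\sum_{i\le j}\rho_i$, with $\rho_i$ independent of $j$. For $b$ we have $\rho_i=\int_{I_i}s\,\mathrm{Ric}_{u_s}\circ dB_s$. Its Stratonovich correction is $O(\varepsilon^2)$. Thus, by (12) for $b$ and by (7) for $\bar b$, in both cases
$$\rho_i=t_i\mathrm{Ric}_i\xi_i+O_i(\varepsilon^2).$$
So these terms satisfy the first two bounds of (C2).

Next, $\partial h_j^{k,a}=\varepsilon(1_{j=k}-\theta/n)e_a$. Hence (9), (12) and (13) give
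$$\bar\delta_\alpha=O_k(1),\qquad\delta_{h^\alpha}-\bar\delta_\alpha=O_k(\varepsilon).$$
Multiplying by $\partial h_j^\alpha$ and summing over $\alpha$ gives the same two bounds for the remaining terms.

Finally, (5) expresses $b_j$ as a sum of stochastic integrals with bounded integrands and bounded Stratonovich corrections. The last bound follows from the Burkholder–Davis–Gundy inequality and Lemma 1. ∎

**Proposition 6.** *There are numbers $\gamma_n\to0$ such that, for all $\psi\in C_c^\infty(\mathcal U_n)$,*
$$\|L\psi-L_n\psi\|_{L^2(\mu)}\le C\|\bar D\psi\|+\gamma_n\big(\|L_n\psi\|+\|\psi\|_\infty\big).$$

*Proof.* **Second-order terms.** Let $\mathsf H_{kl}$ be the matrix $(\mathsf H(h^{k,a},h^{l,a'}))_{a,a'}$. It is a function of the skeleton, and $\mathcal N^2=\sum_{k,l}\omega_k^4|\mathsf H_{kl}|^2$. Summation by parts gives
$$\mathsf H[\Gamma-\bar\Gamma]=\frac1n\sum_{k,l}\langle A_{kl},\mathsf H_{kl}\rangle .$$
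Insert (C1). By Cauchy–Schwarz and (6), the diagonal terms and the remainders have conditional $L^2$ norm at most $C\varepsilon|\mathsf H|_{HS}$. By independence, the terms linear in $\kappa$ have conditional second moment at most
$$\frac C{n^2}\sum_k\omega_k^4\Big(\sum_l|\mathsf H_{kl}|\Big)^2\le\frac Cn\mathcal N^2 .$$
The quadratic terms belonging to distinct pairs $k<l$ are orthogonal. Their total second moment is at most
$$\frac C{n^2}\sum_{k,l}\omega_k^4\omega_l^4|\mathsf H_{kl}|^2\le\frac Cn\mathcal N^2.$$
Thus
$$\|\mathsf H[\Gamma-\bar\Gamma]\|_{L^2(\mu)}\le C\varepsilon\|\mathcal N\|.\tag{16}$$

**First-order terms.** By (C2), $\bar b_j=O(\varepsilon^{-1})$ and $b_j-\bar b_j=O(1)$. Consequently $\|\bar b_j\|_{L^8(\nu_n)}\le C$. By (11),
$$\partial(gb-\bar b)_j=(\partial g_j)b_{j-1}+(g_j-I)\partial b_j+\partial(b-\bar b)_j=\varepsilon^2\kappa_j\bar b_{j-1}+O_j(\varepsilon^2).$$
Write $\psi_j=(Y_{j,a}\psi)_a\in\mathbb R^d$, so that $\sum_j|\psi_j|^2=|\bar D\psi|^2$. Then
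$$\langle gb-\bar b,\bar D\psi\rangle=\varepsilon\sum_j\langle\kappa_j\bar b_{j-1},\psi_j\rangle+O(|\bar D\psi|).$$
The first term on the right has conditional second moment at most
$$\frac{C(\log n)^4}{n}\sum_j|\bar b_{j-1}|^2|\psi_j|^2.$$
Use $|\bar b_{j-1}|^2\le\varepsilon^{-1}+\varepsilon|\bar b_{j-1}|^4$ and Hölder's inequality. The integral of this second moment is then at most
$$C\varepsilon(\log n)^4\Big(\|\bar D\psi\|^2+\frac1n\sum_\alpha\|Y_\alpha\psi\|^2_{L^4(\nu_n)}\Big).\tag{17}$$

To bound the $L^4$ norms, integrate by parts:
$$\int(Y_\alpha\psi)^4\,d\nu_n=\int\psi\,(Y_\alpha\psi)^2\big(\bar\delta_\alpha Y_\alpha\psi-3Y_\alpha Y_\alpha\psi\big)\,d\nu_n.$$
Therefore
$$\|Y_\alpha\psi\|_{L^4}^2\le\|\psi\|_\infty\big(\|\bar\delta_\alpha Y_\alpha\psi\|+3\|Y_\alpha Y_\alpha\psi\|\big).$$
Here $|\bar\delta_\alpha|\le(\log n)^C$, and (F) gives $|Y_\alpha Y_\alpha\psi|\le|\mathsf Hh^\alpha|+C|\bar D\psi|$. Averaging over $\alpha$ gives
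$$\frac1n\sum_\alpha\|Y_\alpha\psi\|_{L^4}^2\le C\|\psi\|_\infty\big(\varepsilon\|\mathcal N\|+\|\bar D\psi\|\big).$$

Combining this with (16) and (17), we find
$$\|L\psi-L_n\psi\|_{L^2(\mu)}\le C\big(\varepsilon\|\mathcal N\|+\|\bar D\psi\|\big)+o(1)\|\psi\|_\infty.$$
Proposition 3 now gives the result. ∎

## 6. Proof of Theorem A for $L$

Let $\chi=\vartheta(\Phi)$, where $\vartheta:\mathbb R\to[0,1]$ is smooth, equals $1$ on $(-\infty,K]$ and vanishes on $[K+1,\infty)$. Then $\chi\in C_c^\infty(\mathcal U_n)$. Since $|\bar D\Phi|\le\Phi$, we have $|\bar D\chi|\le C$.

By (8), (15) and (C2), $L_n\mathsf e_j=O_j(1)$. The chain rule gives $|L_n\chi|\le(\log n)^C\,1_{\{\Phi>K\}}$. By Lemma 2,
$$\|L_n\chi\|\to0,\qquad\|1-\chi\|_{L^2(\mu)}\to0 .$$

Fix $\lambda\ge1$ and a dyadic cylinder function $\varphi$. For large $n$, $\varphi$ is a function of the skeleton. Let $f_n\in H_0^1(\mathcal U_n)$ be the weak solution of
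$$(\lambda-L_n)f_n=\varphi.$$
It is smooth in $\mathcal U_n$ by interior regularity. The weak maximum principle and the energy identity give
$$\|f_n\|_\infty\le\|\varphi\|_\infty,\qquad\|f_n\|+\|\bar Df_n\|\le C\lambda^{-1/2}\|\varphi\|_{L^2(\mu)} .$$
The dyadic cylinder function $F_n=\chi f_n$ satisfies
$$(\lambda-L_n)F_n-\varphi=(\chi-1)\varphi-2\langle\bar D\chi,\bar Df_n\rangle-f_nL_n\chi .$$
The right side has $L^2(\mu)$ norm at most $C\lambda^{-1/2}\|\varphi\|_{L^2(\mu)}+o(1)$. In particular $\|L_nF_n\|$ and $\|F_n\|_\infty$ stay bounded as $n\to\infty$. Also $\|\bar DF_n\|\le C\lambda^{-1/2}\|\varphi\|_{L^2(\mu)}$. Proposition 6 yields
$$\limsup_{n\to\infty}\|(\lambda-L)F_n-\varphi\|_{L^2(\mu)}\le C\lambda^{-1/2}\|\varphi\|_{L^2(\mu)},$$
with $C$ independent of $\lambda$ and $\varphi$.

Choose $\lambda$ so that $C\lambda^{-1/2}\le\frac12$. Suppose that $\zeta\in L^2(\mu)$ is orthogonal to $(\lambda-L)F$ for every dyadic cylinder function $F$. Then
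$$|\mathbb E[\zeta\varphi]|\le\tfrac12\|\zeta\|_{L^2(\mu)}\|\varphi\|_{L^2(\mu)}$$
for a dense set of $\varphi$, so $\zeta=0$. Thus $\lambda-L$ has dense range. As $L$ is symmetric and nonpositive, it is essentially self-adjoint on dyadic cylinder functions, and hence on Cyl. ∎

## 7. The damped operator

Now $\theta=0$. We construct a polygonal operator $\tilde L_n$ and verify (F), (C1) and (C2) for it.

**The continuous operator.** Define $Q$ and $S$ by
$$\dot Q_t=-\tfrac12\mathrm{Ric}_{u_t}Q_t,\quad Q_0=I,\qquad S_t=Q_t\int_0^tQ_s^{-1}Q_s^{-T}ds.$$
The reproducing kernel of the damped norm is $S_sQ_t^T$ for $s\le t$. For $F=f(x_{t_1},\dots,x_{t_n})$, with arbitrary times, the damped gradient is $\sum_{j,a}\zeta_{j,a}\ell^{j,a}$, where
$$\zeta_{j,a}=\langle\nabla_jf,u_{t_j}Q_{t_j}e_a\rangle,\qquad\ell^{j,a}_s=Q_s\int_0^{s\wedge t_j}Q_r^{-1}Q_r^{-T}e_a\,dr .$$
Formula (3) holds for adapted $h$ with bounded derivative, by approximation with elementary processes. It applies to functions involving $Q_t$, by Euler approximation of the equation for $Q$. Hence
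$$\tilde LF=\sum_{j,a}\big(D_{\ell^{j,a}}\zeta_{j,a}-\zeta_{j,a}\delta_{\ell^{j,a}}\big).$$

We have $D_h\mathrm{Ric}_u=(\nabla_{uh}\mathrm{Ric})_u+[\mathrm{Ric}_u,q_h]$. So $Z=q_hQ+D_hQ$, the covariant derivative of $uQ$ read in the frame $u$, satisfies
$$dZ=R_u(\circ dB,h)Q-\tfrac12\mathrm{Ric}_uZ\,dt-\tfrac12(\nabla_{uh}\mathrm{Ric})_uQ\,dt .$$
Also $\ell^{j,a}=Se_a$ up to time $t_j$, and $\sum_a\delta_{\ell^{j,a}}e_a=\int_0^{t_j}Q_s^{-1}dB_s$. Thus the first-order part of $\tilde LF$ is $\sum_j\langle\nabla_jf,u_{t_j}b_{t_j}\rangle$, where
$$b_t=Q_t\int_0^tQ_s^{-1}(T_s\,dB_s+c_s\,ds),\qquad T_s\xi=\sum_aR_{u_s}(\xi,S_se_a)Q_se_a-\xi,\tag{18}$$
and $c_s$ is bounded. On our grid, $\tilde L$ therefore has the form (15), with this $b$ and with $\Gamma_{kl}=g_kS_{t_k}(g_lQ_{t_l})^T$ for $k\le l$.

**The polygonal operator.** Put
$$J_j=I-\tfrac1{2n}\mathrm{Ric}_j,\qquad\bar Q_j=J_j\cdots J_1,\qquad\bar S_j=\frac1n\bar Q_j\sum_{i\le j}\bar Q_i^{-1}\bar Q_i^{-T}.$$
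The vectors $\tilde h^{k,a}_j=\varepsilon1_{j\ge k}\bar Q_j\bar Q_k^{-1}e_a$ form an orthonormal basis for the squared norm $n\sum_j|w_j-J_jw_{j-1}|^2$. This is uniformly equivalent to $|w|^2$. Let $\tilde Y_\alpha$ be the corresponding vector fields, and set
$$\tilde L_n\psi=\operatorname{div}\sum_\alpha(\tilde Y_\alpha\psi)\tilde Y_\alpha.$$
It has the form (15), with $\bar\Gamma_{kl}=\bar S_k\bar Q_l^T$ for $k\le l$.

**Verification of (F).** Write $\nabla_{X_w}\tilde Y_{k,a}=X_z$. Then $z_j=0$ for $j<k$, and $z_k=\varepsilon\bar q_w(k)e_a$. Since $X_wJ_j=[J_j,\bar q_w(j-1)]+O(\varepsilon^2|w|_\infty)$, for $j>k$ we have
$$z_j=J_jz_{j-1}+\partial\bar q_w(j)\,\tilde h_j^{k,a}+O(\varepsilon^3|w|_\infty).\tag{19}$$
The rotation term in (F) solves the homogeneous recursion with the same value at $k$. By (7), the remainder has norm at most $C|w|_\infty$. So (F) holds.

The proof of Proposition 3 now applies in the damped norm. It bounds the corresponding quantity $\tilde{\mathcal N}$ in terms of $\tilde L_n\psi$. Since $|h^\alpha-\tilde h^\alpha|\le C\varepsilon$, (6) gives $\mathcal N\le C\tilde{\mathcal N}$.

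**Verification of (C1).** Abbreviate $Q_j=Q_{t_j}$ and $S_j=S_{t_j}$. Lemma 4 gives
$$Q_jQ_{j-1}^{-1}=J_j+O_j(\varepsilon^3).\tag{20}$$
Hence $Q_j-\bar Q_j$ and $S_j-\bar S_j$ are $O(\varepsilon)$, and their increments are $O_j(\varepsilon^3)$. It follows that
$$n\,\partial(gS)_k=n\,\partial\bar S_k+\kappa_k\bar S_{k-1}+O_k(\varepsilon),$$
and likewise for $Q$. This gives (C1) off the diagonal.

On the diagonal, put $J=g_kQ_kQ_{k-1}^{-1}g_{k-1}^{-1}=I+O_k(\varepsilon^2)$. The definition of $S$ gives
$$\Gamma_{k,k-1}=J\Gamma_{k-1,k-1},\qquad\Gamma_{kk}=J\Gamma_{k-1,k-1}J^T+\varepsilon^2I+O(\varepsilon^4).$$
So the mixed difference of $\Gamma$ at $(k,k)$ equals
$$(J-I)\Gamma_{k-1,k-1}(J-I)^T+\varepsilon^2I+O(\varepsilon^4)=\varepsilon^2I+O_k(\varepsilon^4).$$
The same calculation applies to $\bar\Gamma$, with $J_k$ in place of $J$. Thus $A_{kk}=O_k(1)$.

**Verification of (C2).** The vector $\tilde h^\alpha_j$ does not depend on $x_j$. So (9) also computes the divergence of $\tilde Y_\alpha$. The Ricci terms cancel to leading order, leaving
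$$-\operatorname{div}\tilde Y_{k,a}=\varepsilon^{-1}\langle\xi_k,e_a\rangle+O(\varepsilon).$$
The drift of $\tilde L_n$ is $X_{\bar b}=\sum_\alpha\big(\nabla_{\tilde Y_\alpha}\tilde Y_\alpha+(\operatorname{div}\tilde Y_\alpha)\tilde Y_\alpha\big)$. Sum (19) with $w=\tilde h^\alpha$, and use (7). This gives
$$\bar b_j=J_j\bar b_{j-1}+\bar T_j\xi_j+O_j(\varepsilon^2),\qquad\bar T_j\xi=\sum_aR_j(\xi,\bar S_je_a)\bar Q_je_a-\xi .$$
In particular $\bar b_j=O(\varepsilon^{-1})$ and $\partial\bar b_j=O_j(\varepsilon)$.

By (18) and (12),
$$b_j=Q_jQ_{j-1}^{-1}b_{j-1}+\bar T_j\xi_j+O_j(\varepsilon^2).$$
So $b_j=O(\varepsilon^{-1})$, and by (20) $b$ satisfies the same recursion as $\bar b$, with an error of the same order. Subtracting gives $b_j-\bar b_j=O(1)$, and then $\partial(b-\bar b)_j=O_j(\varepsilon^2)$. The moment bound in (C2) follows from (18).

The proof of Proposition 6 uses the two operators only through (15), (C1), (C2) and Proposition 3. It therefore holds for $\tilde L$ and $\tilde L_n$. Section 6 then applies with the equivalent gradient norm. This completes the proof of Theorem A. ∎

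## 8. Proof of Theorem B

In this section $\|\cdot\|$ denotes $L^2(\Omega)$ norms, and $\mathbf D$ is the Malliavin derivative on $\Omega$. Let $P_t=X(x_t)^*X(x_t)$, an orthogonal projection of $\mathbb R^m$. Let $\mathcal S$ be the algebra of $x$-measurable functionals that are smooth in Malliavin's sense. We use three facts from [EL1, EL2]. The last two rest on the filtering formulae of [EY] and [ELL, Chapter 4].

**(a)** $\mathcal S\subset\mathbb D^{2,1}(\mu)$, and $\mathbb D^{2,1}(\mu)$ embeds continuously in $\mathbb D^{2,1}(\Omega)$ [EL1, Theorems 1 and 3].

**(b)** For $f\in\mathbb D^{2,1}(\mu)$, the process $\tilde Df:=\Pi\mathbf Df$ is an isometric image of the damped gradient. Thus $\tilde{\mathcal E}(f,f')=\mathbb E\langle\tilde Df,\tilde Df'\rangle$ [EL1, §3.2 and Proposition 9].

**(c)** For adapted square-integrable $\alpha$, we have $\Pi\int\langle\alpha_t,dW_t\rangle=\int\langle P_t\Pi\alpha_t,dW_t\rangle$ [EL1, Lemma 6].

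The operator $\tilde D$ is a derivation on $\mathcal S$, and $|\tilde DP_t|\le C$ by (b).

**Lemma 7.** *There is a constant $C_0$ such that, for every $t\in[0,1]$ and every $Z\in\mathcal S^m$,*
$$\|P_t\tilde D(P_tZ)\|^2\le\|\tilde DZ\|^2+C_0\|Z\|^2 .$$

*Proof.* Write $P=P_t$, $U=PZ$ and $V=Z-U$. Differentiating $PU=U$ and $PV=0$ gives
$$(I-P)\tilde DU=(\tilde DP)U,\qquad P\tilde DV=-(\tilde DP)V.$$
Therefore
$$\begin{aligned}|\tilde DZ|^2&=|P\tilde DU-(\tilde DP)V|^2+|(I-P)\tilde DV+(\tilde DP)U|^2\\&\ge|P\tilde DU|^2-2\langle\tilde DU,(\tilde DP)V\rangle+\tfrac12|\tilde DV|^2-C|Z|^2 .\end{aligned}\tag{21}$$

The entries $P_{ij}$ are cylinder functions. We can therefore move the derivative off $U$ in the cross term:
$$\mathbb E\langle\tilde DU,(\tilde DP)V\rangle=-\sum_{i,j}\mathbb E\Big[U_i\big(V_j\,\tilde LP_{ij}+\langle\tilde DP_{ij},\tilde DV_j\rangle\big)\Big].\tag{22}$$
Put $\Lambda=\tilde LP_{ij}$. Then $|\Lambda|\le C(1+|b_t|)$, with $b_t$ as in (18). The integrands in (18) are bounded, so $\mathbb Ee^{c\Lambda^2}\le C$ for some $c>0$, uniformly in $t$.

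For $f\in\mathcal S$, the entropy inequality, Gross's logarithmic Sobolev inequality on $\Omega$ [G], and facts (a) and (b) give
$$c\,\mathbb E[\Lambda^2f^2]\le\operatorname{Ent}(f^2)+\|f\|^2\log\mathbb Ee^{c\Lambda^2}\le C\big(\|\tilde Df\|^2+\|f\|^2\big).$$
So (22) is bounded in absolute value by $C\|U\|(\|\tilde DV\|+\|V\|)$. Take expectations in (21). The term $\frac12\|\tilde DV\|^2$ absorbs this bound up to $C\|Z\|^2$. ∎

Let $\mathcal P_N$ be the space of sums of multiple Wiener integrals of order at most $N$ with bounded kernels. By (c), $\Pi$ turns these into iterated Itô integrals against $P_t\,dW_t$. Hence $\Pi\mathcal P_N\subset\mathcal S$. We prove by induction on $N$ that
$$\|\tilde D\Pi F\|^2\le(1+C_0)\|\mathbf DF\|^2\qquad(F\in\mathcal P_N).\tag{23}$$
The case $N=0$ is trivial.

For $F\in\mathcal P_N$, write $F=\mathbb EF+\int_0^1\langle\alpha_t,dW_t\rangle$. The process $\alpha$ is adapted, its components lie in $\mathcal P_{N-1}$, and
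$$\|\mathbf DF\|^2=\int_0^1\big(\|\alpha_t\|^2+\|\mathbf D\alpha_t\|^2\big)dt .$$
Put $Z_t=\Pi\alpha_t$. By (c), this process is adapted and $\Pi F=\mathbb EF+\int_0^1\langle P_tZ_t,dW_t\rangle$. Differentiate and apply (c) again, to get
$$\tilde D_s\Pi F=P_sZ_s+\int_s^1\big\langle P_t\tilde D_s(P_tZ_t),dW_t\big\rangle .$$
This is the derivative formula associated with the damped Markovian connection of [CF]. The Itô isometry, Lemma 7 and the induction hypothesis now give
$$\begin{aligned}\|\tilde D\Pi F\|^2&=\int_0^1\big(\|P_tZ_t\|^2+\|P_t\tilde D(P_tZ_t)\|^2\big)dt\\&\le\int_0^1\big((1+C_0)\|\alpha_t\|^2+\|\tilde D\Pi\alpha_t\|^2\big)dt\le(1+C_0)\|\mathbf DF\|^2 .\end{aligned}$$
This proves (23).

The union of the spaces $\mathcal P_N$ is dense in $\mathbb D^{2,1}(\Omega)$, and $\Pi$ is a contraction of $L^2$. By (b) and (23), $\Pi$ is bounded from $\mathbb D^{2,1}(\Omega)$ into $\mathbb D^{2,1}(\mu)$. The other assertions follow from (a) and the identity $\Pi(f\circ\mathcal I)=f$. ∎

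## 9. Proof of Corollary C

1. There is only one self-adjoint extension, so there is only one Markovian self-adjoint extension.

2. By the Riesz representation theorem there is $f'\in\mathbb D^{2,1}(\mu)$ such that
$$\mathcal E(f',F)+\mathbb E[f'F]=\mathbb E[f(1-L)F]\qquad(F\in\mathrm{Cyl}).$$
Then $f-f'$ is orthogonal to $(1-L)\mathrm{Cyl}$, which is dense by Theorem A. So $f=f'$.

3. Let $(Z_t)$ be such a solution. Since its marginals equal $\mu$, Theorem A extends the martingale property to all of $\operatorname{Dom}\bar L$. Applying it to $(\lambda-\bar L)^{-1}\varphi$, with $\varphi\in\mathrm{Cyl}$, gives
$$\mathbb E\Big[\int_0^\infty e^{-\lambda t}\varphi(Z_{s+t})\,dt\,\Big|\,\mathcal F_s\Big]=(\lambda-\bar L)^{-1}\varphi(Z_s).$$
Uniqueness of Laplace transforms gives $\mathbb E[\varphi(Z_{s+t})\mid\mathcal F_s]=e^{t\bar L}\varphi(Z_s)$. ∎

## References

[Ac] E. Acosta, On the essential self-adjointness of Dirichlet operators on group-valued path space, *Proc. Amer. Math. Soc.* 122 (1994).

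[A1] S. Aida, On the Ornstein–Uhlenbeck operators on Wiener–Riemannian manifolds, *J. Funct. Anal.* 116 (1993).

[A2] S. Aida, Sobolev spaces over loop groups, *J. Funct. Anal.* 127 (1995).

[AD] L. Andersson and B. K. Driver, Finite dimensional approximations to Wiener measure and path integral formulas on manifolds, *J. Funct. Anal.* 165 (1999).

[BGV] N. Berline, E. Getzler and M. Vergne, *Heat Kernels and Dirac Operators*, Springer, 1992.

[CF] A. B. Cruzeiro and S. Fang, Une inégalité $L^2$ pour des intégrales stochastiques anticipatives sur une variété riemannienne, *C. R. Acad. Sci. Paris* 321 (1995).

[D1] B. K. Driver, A Cameron–Martin type quasi-invariance theorem for Brownian motion on a compact Riemannian manifold, *J. Funct. Anal.* 110 (1992).

[D2] B. K. Driver, Integration by parts for heat kernel measures revisited, *J. Math. Pures Appl.* 76 (1997).

[DR] B. K. Driver and M. Röckner, Construction of diffusions on path and loop spaces of compact Riemannian manifolds, *C. R. Acad. Sci. Paris* 315 (1992).

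[Eb] A. Eberle, *Uniqueness and Non-Uniqueness of Semigroups Generated by Singular Diffusion Operators*, Lecture Notes in Math. 1718, Springer, 1999.

[ELL] K. D. Elworthy, Y. Le Jan and X.-M. Li, *The Geometry of Filtering*, arXiv preprint, 2008; Birkhäuser, 2010.

[EL1] K. D. Elworthy and X.-M. Li, Intertwining and the Markov uniqueness problem on path spaces, arXiv:1911.10969.

[EL2] K. D. Elworthy and X.-M. Li, Itô maps and analysis on path spaces, *Math. Z.* 257 (2007); arXiv:math/0605089.

[EY] K. D. Elworthy and M. Yor, Conditional expectations for derivatives of certain stochastic flows, *Séminaire de Probabilités XXVII*, Lecture Notes in Math. 1557, 1993.

[G] L. Gross, Logarithmic Sobolev inequalities, *Amer. J. Math.* 97 (1975).

[H] E. P. Hsu, *Stochastic Analysis on Manifolds*, Amer. Math. Soc., 2002.

[Lu] M. Ludewig, Strong short time asymptotics and convolution approximation of the heat kernel, arXiv:1607.05152.
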